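\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
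\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\title[Serre uniformity on Shimura curves]{Serre's uniformity question for Shimura curves over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the Shimura curve of a quaternion algebra of non-trivial discriminant over a totally real field $F\neq\Q$. We answer Serre's uniformity question affirmatively, non-split Cartan case included, for the non-CM points of $X$ whose field of definition has no subfield of index two containing $F$. The bound depends only on the quaternion algebra and on the degree of the point. For arbitrary points of bounded degree we exclude the split Cartan case, and we show that the other cases can occur only at points which are Galois conjugate to an Atkin--Lehner image. The results are unconditional.
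\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field, and let $B$ be a quaternion algebra over $F$ of discriminant $\fD$ which is split at exactly one real place. A maximal order of $B$ determines a Shimura curve $X$ over $F$. For each prime $\fp\nmid\fD$ there is a covering $X(\fp)\to X$ with group $\PGL_2(\F_\fp)$, and its fibre above a non-CM point $x\in X(\overline F)$ gives a representation
\[ \rho_{x,\fp}:\Gal(\overline F/F(x))\longrightarrow \PGL_2(\F_\fp). \]
We call $\fp$ \emph{exceptional for $x$} if the image does not contain $\PSL_2(\F_\fp)$. The uniformity question asks whether the exceptional primes are bounded independently of $x$ when $x$ runs through the points over a given number field. Serre \cite{Ser72} raised it for $B=M_2(\Q)$, that is, for elliptic curves, and Darmon \cite[Conjecture 4.1]{Dar00} has conjectured the analogue for abelian varieties of $\mathrm{GL}_2$-type. For elliptic curves over $\Q$ one has the following.

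\begin{theorem}[Serre \cite{Ser72}, Mazur \cite{Maz78}, Bilu and Parent \cite{BP11}]\label{thm:classical}
There is a constant $p_0$ such that, if $p>p_0$ is exceptional for a non-CM elliptic curve over $\Q$, then the image of the mod $p$ representation lies in the normaliser of a non-split Cartan subgroup.
\end{theorem}

Building on Darmon and Merel \cite{DM97}, Lemos \cite{Lem19} excluded the remaining case for curves with a non-trivial rational cyclic isogeny. The theorems of Mazur, Bilu--Parent and Lemos all depend on the cusps of modular curves. When $B$ is a division algebra there are no cusps, and the results known to us come from Momose's method of isogeny characters \cite{Mom95}. They concern the Borel case over a fixed field.

\begin{theorem}[Arai and Momose \cite{AM14}]
Let $B$ be an indefinite quaternion division algebra over $\Q$, and let $k$ be a quadratic field which is not imaginary of class number one. For $p$ large in terms of $B$ and $k$, the Shimura curve of level $\Gamma_0(p)$ has no non-CM point over $k$.
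\end{theorem}

This was extended to certain fields of higher degree by Arai \cite{Ara}, and to totally indefinite algebras over totally real fields by Matsuda \cite{Mat}. Our main result treats all the maximal subgroups of $\PGL_2(\F_\fp)$ when $F\ne\Q$, with a bound which depends on the field of definition only through its degree.

\begin{theorem}\label{thm:main}
Suppose that $F\neq\Q$ and $\fD\neq(1)$. For every $d\geq1$ there is a constant $C(B,d)$ with the following property. Let $x\in X(\overline F)$ be a non-CM point with $[F(x):F]\le d$, and suppose that $F(x)$ has no subfield of index two containing $F$. Then every exceptional prime for $x$ has norm at most $C(B,d)$.
\end{theorem}

The hypothesis on $F(x)$ holds for \emph{every} point of $X(k)$ if $k/F$ has degree greater than two and no intermediate fields. Over such fields the uniformity question is therefore settled. In Section~\ref{sec:examples} we give a curve $X$ and infinitely many quartic extensions $k/F$ of this kind for which $X(k)$ is infinite.

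Without any hypothesis on $\fD$ or on the subfields of $F(x)$ we obtain the analogue of the theorem of Bilu and Parent, in every degree.

\begin{theorem}\label{thm:split}
Suppose that $F\ne\Q$. Let $x\in X(\overline F)$ be a non-CM point with $[F(x):F]\le d$, and let $\fp$ be exceptional for $x$, with $\Nm\fp$ sufficiently large in terms of $B$ and $d$. Then the image of $\rho_{x,\fp}$ lies in a Borel subgroup or in the normaliser of a non-split Cartan subgroup. It does not lie in the normaliser of a split Cartan subgroup.
\end{theorem}

Both theorems rest on a description of the points of bounded degree on $X_H=X(\fp)/H$ for these two kinds of subgroup. Let $w_\fD$ be the product of the Atkin--Lehner involutions at the primes dividing $\fD$, and put
\begin{equation}\label{eqn:w}
w=\begin{cases} w_\fD w_\fp & \text{if $H$ is a Borel subgroup},\\ w_\fD & \text{if $H$ is the normaliser of a non-split Cartan subgroup}.\end{cases}
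\end{equation}

\begin{theorem}\label{thm:conj}
Suppose that $F\neq\Q$, that $H$ is as in \eqref{eqn:w}, and that $\Nm\fp$ is sufficiently large in terms of $B$ and $d$. Then every non-CM point $x\in X_H(\overline F)$ with $[F(x):F]\le d$ is conjugate to $wx$ under $\Gal(\overline F/F)$.
\end{theorem}

We do not exclude the points which \emph{are} conjugate to their image under $w$. They come from $X_H/w$, on which all newforms have odd sign, and this is the same obstacle that leaves Serre's question open over $\Q$. In particular we prove nothing about non-split Cartan normalisers when $\fD=(1)$. Our argument also gives no explicit value for $C(B,d)$.

Here is the idea of the proof. Let $D$ be the sum of the conjugates of $x$. As in the work of Mazur and Merel \cite{Mer96}, the class of $D$ is torsion in every factor of the Jacobian whose $L$-function does not vanish at $1$. Expanding $L(f,1)$ as a series turns this into a linear relation among the N\'eron--Tate pairings of $D$ with its Hecke translates. We show that, unless $wD=D$, the terms in which a point is paired with itself outweigh all the others, which is a contradiction. In place of the formal immersion at a cusp we use Theorem~\ref{thm:gcd}, which says that two distinct points of high level cannot be congruent modulo an ideal whose size is comparable with their heights.

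Several of the ingredients have antecedents. The use of isogeny estimates to make heights large is due to Bilu and Parent. Parent \cite{Par18} combined the winding quotient with Arakelov theory and obtained, under Brumer's conjecture, a height bound $O(p^5\log p)$ for quadratic points of $X_0(p)$ not coming from $X_0^+(p)(\Q)$. Our upper bound for the pairing of two points is a version of Mumford's inequality \cite{Mum65} which is uniform in the level. The discriminant $\fD$ supplies forms of even sign in the way that the auxiliary level does in \cite{DM97,Lem19}. Finally, the auxiliary construction behind Theorem~\ref{thm:gcd} is in the spirit of the method of global relations of Bombieri and Andr\'e \cite{And89}.

The paper is organised as follows. Section~\ref{sec:prelims} fixes notation and collects what we need about Shimura curves. Section~\ref{sec:gcd} bounds congruences between two points, and Section~\ref{sec:pairing} deduces estimates for the N\'eron--Tate pairing. Theorem~\ref{thm:conj} is proved in Section~\ref{sec:L}, and Theorems~\ref{thm:main} and~\ref{thm:split} in Section~\ref{sec:subgroups}. Section~\ref{sec:examples} contains two examples.

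\section{Notation and Preliminaries}\label{sec:prelims}

The following notation is in force throughout.
\begin{align*}
F &: \mbox{a totally real field of degree $n\geq2$}\\
\tau &: \mbox{the real place of $F$ at which $B$ is split}\\
G &: \mbox{the algebraic group $B^\times/F^\times$ over $F$}\\
U &: \mbox{the image in $G(\mathbb A_f)$ of $\widehat\OO_B^\times$, for a maximal order $\OO_B$}\\
X &: \mbox{the canonical model over $F$ of $G(F)\backslash \HH^\pm\times G(\mathbb A_f)/U$}\\
\fp &: \mbox{a prime of $F$, of norm $q$ and residue characteristic $p$}\\
H &: \mbox{a Borel subgroup or a non-split Cartan normaliser in $\PGL_2(\F_q)$}\\
\nu &: \mbox{the index of $H$, equal to $q+1$ or $q(q-1)/2$ respectively}\\
\pi &: \mbox{the map which forgets the level structure at $\fp$}\\
J &: \mbox{the Jacobian $\mathrm{Pic}^0(X_H/F)$}\\
\langle\ ,\ \rangle &: \mbox{the N\'eron--Tate pairing, with norm $\|\cdot\|$.}
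\end{align*}
We speak of the \emph{Borel case} and the \emph{non-split case}. Constants may depend on $B$, on $d$ and on the auxiliary choices made below, but never on $\fp$ or on the points considered. We always take $q$, and hence $p$, to be sufficiently large. The curve $X$ need not be geometrically connected, but $\pi$ is a bijection on geometric components because $H\not\subseteq\PSL_2(\F_q)$. Our general reference is \cite[Chapter 3]{YZZ13}.

Absolute values extend the usual ones on $\Q$. The symbol $\sum_v$ denotes the sum over the places of a sufficiently large number field $k$, with weights $[k_v:\Q_v]/[k:\Q]$.

\begin{definition}
A family $(c_v)$ of non-negative real numbers, depending on $\fp$, is \textbf{negligible} if $c_v=O(1)$ above a fixed finite set of places of $\Q$, $c_v=O(\log p)$ above $p$, and $c_v=0$ elsewhere. Then $\sum_vc_v=O(\log q)$. We allow $(c_v)$ to be enlarged from one line to the next.
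\end{definition}

\subsection{Hecke orbits}

A non-CM point of $\HH^\pm$ has trivial stabiliser in $G(F)$. The Hecke orbit of a non-CM point of $X$ is therefore a copy of $G(\mathbb A_f)/U$. This is a restricted product of vertex sets of trees: the Bruhat--Tits tree at $v\nmid\fD$, and a single edge at $v\mid\fD$. For $x,y$ in one orbit put $\fd(x,y)=\prod_v v^{\dist_v(x,y)}$. We use the same notation for prime-to-$\fp$ Hecke orbits on $X_H$.

For $\fm$ prime to $\fp$, let $T_\fm$ be the Hecke correspondence on $X_H$, where $T_{v^i}=w_v^i$ for $v\mid\fD$. For non-CM $y$,
\begin{equation}\label{eqn:hecke}
T_\fm y=\sum_{x\,:\,\fm=\fd(x,y)\fa^2}x,
\end{equation}
the sum being over those $x$ for which such an integral ideal $\fa$ exists.

Let $\xi$ be the orbifold canonical class, scaled to have degree one on each geometric component. For a point $x$, let $[x]$ be the class of $x$ minus the restriction of $\xi$ to the component of $x$, and extend this notation linearly. The maps between our curves are unramified as maps of orbifolds, so $x\mapsto[x]$ commutes with pull-back, push-forward, $T_\fm$ and $w$.

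\subsection{Integral models}

We introduce a fixed auxiliary level in order to remove elliptic points. Consider the non-trivial elements of finite order in $B'^\times/F^\times$, for quaternion division algebras $B'$ over $F$, whose reduced norm has even valuation at every finite place. Their orders are bounded, and they generate only finitely many quadratic extensions of $F$. For each such extension choose two primes which are inert in it and divide neither $\fD$ nor any of these orders. Let $\fn$ be the product of the distinct primes chosen. None of these elements lies in an Iwahori subgroup at a prime chosen for its field, so the level $\Gamma_0(\fn)$ is sufficiently small, even after one prime is removed from $\fn$.

Let $Y$, $Y_H$ and $Y(\fp)$ be obtained from $X$, $X_H$ and $X(\fp)$ by adding this level. The geometric components of $Y$ are defined over an extension of $F$ unramified at all finite places, and they have a common genus $g_Y\geq2$. Fix a Weil height $h\geq1$ on $X$ whose pull-back to $Y$ is a height for the class $\xi$ of $Y$. We also write $h$ for its pull-back to any covering of $X$.

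\begin{theorem}[Carayol \cite{Car86}, \v Cerednik and Drinfeld; see also \cite{Jar99,Var98}]\label{thm:models}
\leavevmode
\begin{enumerate}
\item The curve $Y$ has a proper regular semistable model over $\OO_F$, smooth away from $\fD\fn$. The normalisation of this model in $Y(\fp)$ is finite \'etale over it away from $\fp$.
\item At $v\mid\fn$, and at $v=\fp$ in the Borel case, the resulting model of $Y_H$ is regular and semistable. Each geometric component reduces to two smooth curves crossing at the supersingular points.
\item At $v\mid\fD$ the components of the geometric special fibre of $Y_H$ are projective lines. Each connected component of the dual graph is a free quotient of the Bruhat--Tits tree by a congruence subgroup of a totally definite quaternion algebra.
\item Over $F_\fp^{\mathrm{nr}}$, the stabiliser of an irreducible component of the special fibre of $Y(\fp)$ is a Borel subgroup of $\PGL_2(\F_q)$.
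\item For a point $y$ of $Y$ over a finite extension $L$ of the completion of $F_\fp^{\mathrm{nr}}$, the Galois action on the fibre of $Y(\fp)$ above $y$ is the projectivisation of the action on the $\fp$-torsion of a divisible $\OO_{F,\fp}$-module over $\OO_L$ of dimension one and height two.
\end{enumerate}
\end{theorem}

In (2) the number of crossing points is $\gg\nu$. This follows from (1) when $v\mid\fn$, and from the genus formula when $v=\fp$.

We shall need two spectral gaps, both obtained through the Jacquet--Langlands correspondence. At every archimedean place the components of $Y_H$ are congruence quotients of $\HH$, so the first non-zero eigenvalue of the Laplacian is at least $3/16$ \cite{GJ78}. For the graphs in (3), the adjacency eigenvalues other than $\pm(\Nm v+1)$ have absolute value at most $2\sqrt{\Nm v}$ \cite{Bla06}.

\subsection{An abelian scheme}\label{ssec:abelian}

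Choose a CM extension $K/F$ inside $B$, and regard $B$ as a right $K$-vector space. The reduced norm is a hermitian form, of signature $(1,1)$ at $\tau$ and definite at the other real places. Its special unitary group is the norm one group $B^1$, acting on the left. Shimura's construction \cite{Shi63} thus attaches to each $\OO_K$-lattice $\Lambda\subset B$ a family over $\HH$ of polarised abelian varieties with $\OO_K$-action and with first homology $\Lambda$. The signature of the action is $(1,1)$ at $\tau$ and $(2,0)$ at the other places.

Each component of $Y(\C)$ is associated with a maximal order $\OO$ of $B$. Take $\Lambda=\OO\cdot\OO_K$ and $\Gamma=B^1\cap(1+n_0\OO)$, where $n_0\geq3$ is a fixed integer divisible by $\fn$. The group $\Gamma$ is torsion-free and $\Gamma\backslash\HH$ is a component of a fine moduli scheme. Let $S$ be the disjoint union of these curves. Over some fixed number field $k_0\supseteq F$ we have a finite \'etale surjection $S\to Y$ and a polarised abelian scheme $\cA\to S$ with $\OO_K$-action and level $n_0$ structure.

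The Hodge bundle is ample on the projective curve $S$, so $h(s)$ and $\max(1,h_{\mathrm{Fal}}(\cA_s))$ are bounded by constant multiples of one another. If $s$ is not a CM point then it is Hodge generic, and all endomorphisms of $\cA_s$ commute with $B^1$.

\begin{lemma}\label{lem:hecke_height}
If $x,y$ lie in the same non-CM Hecke orbit of $X$, then $h(y)\ll h(x)+\log\Nm\fd(x,y)$.
\end{lemma}

\begin{proof}
Put $\fd=\fd(x,y)$. The two points are represented by $z$ and $\gamma z$ on components with data $(\OO,\Lambda)$ and $(\OO',\Lambda')$, where $\gamma\in B^\times$ and $\fd\,\gamma\OO\gamma^{-1}\subseteq\OO'$. After scaling $\gamma$ by an element of $F^\times$ we have $\gamma\Lambda\subseteq\Lambda'$ with index $\ll\Nm\fd^2$. So the corresponding fibres of $\cA$ are linked by an isogeny of that degree, and their Faltings heights differ by $O(1+\log\Nm\fd)$.
\end{proof}

By strong approximation, $\Gamma$ acts on $\Lambda/\fp\Lambda\cong\F_q^2\otimes_{\F_q}(\OO_K/\fp)$ through the whole of $\SL_2(\F_q)$. Geometric monodromy therefore generates a local system of algebras $\cR\subset\End(\cA[\fp])$ with fibre $M_2(\F_q)$. It is defined over $k_0$, since the geometric fundamental group is normal in the arithmetic one.

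Over $\C$, the covering $S\times_YY_H\to S$ parametrises the Borel subalgebras of $\cR$ in the Borel case, and the subfields of $\cR$ which are quadratic over its centre in the non-split case. This covering has no non-trivial automorphism, because $H\cap\PSL_2(\F_q)$ is its own normaliser in $\PSL_2(\F_q)$. Hence the description is valid over $k_0$.

\begin{theorem}[Masser and W\"ustholz \cite{MW95}]\label{thm:MW}
Let $A$ be an abelian variety over a number field $k$. There are constants $C$ and $c$, depending only on $\dim A$, such that for every prime $p>C\max([k:\Q],h_{\mathrm{Fal}}(A))^{c}$ the Galois module $A[p]$ is semisimple and all its endomorphisms come from $\End_k(A)$.
\end{theorem}

\begin{corollary}\label{cor:large_height}
There is a constant $\delta>0$ such that $h(x)\gg q^\delta$ for every non-CM point $x$ of $X_H$ with $[F(x):F]\le d$.
\end{corollary}

\begin{proof}
Lift $x$ to a point of $S\times_YY_H$ over a field $k\supseteq k_0$ of bounded degree, and let $s$ be its image in $S$. In the non-split case, make a quadratic extension of $k$ so that the Galois group fixes the distinguished subfield of $\cR_s$ pointwise. Suppose that the conclusion of Theorem~\ref{thm:MW} holds for $\cA_s$ and $p$.

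We claim that the Galois group commutes with a non-central element of $\cR_s$. This is clear in the non-split case. In the Borel case, the Galois group acts $\OO_K$-linearly and normalises $\cR_s$, so it acts through $\cR_s^\times\cdot(\OO_K/\fp)^\times$, by triangular matrices. By semisimplicity its unipotent subgroup is trivial. Its projective image thus has order prime to $p$ and lies in a split torus, which proves the claim.

The non-central element then comes from an endomorphism of $\cA_s$. This is impossible, since such endomorphisms commute with $\cR_s$. Hence $p\ll h(x)^c$, and we conclude using $q\le p^n$.
\end{proof}

\subsection{Discs and sheets}

We define a distance $d_v$ on $Y$ at each place $v$. If $v$ is finite, the complement of the skeleton of the semistable model in the Berkovich curve is a disjoint union of open discs. We normalise each to have radius one, and let $d_v(z,z')$ be the distance in the disc containing both points if there is one, and $1$ otherwise. If $v$ is archimedean, $d_v$ is the hyperbolic distance divided by a fixed number smaller than all injectivity radii of $Y$, truncated at $1$. Put $r_v=|p|_v^3$ for finite $v$ and $r_v=1$ for archimedean $v$.

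\begin{lemma}\label{lem:split_discs}
The covering $Y(\fp)\to Y$ is trivial over each disc $\{z':d_v(z,z')<r_v\}$.
\end{lemma}

\begin{proof}
This is clear for archimedean $v$. For finite $v\nmid p$ it follows from Theorem~\ref{thm:models}(1), because the disc lies in one residue class. Let $v\mid p$. As $p$ is large, $S\to Y$ extends to a finite \'etale map of smooth models and $\cA$ extends to an abelian scheme. It suffices to trivialise $\cA[p]$ over a closed disc of radius $|p|^3$ in $S$. Over such a disc $\cA$ is constant modulo $p^3$. The scheme $\cA[p]$ is a finite flat complete intersection whose module of differentials is killed by $p$. By Hensel's lemma each of its sections modulo $p^3$ agrees modulo $p^2$ with a unique true section. So every point of the central fibre extends over the disc.
\end{proof}

\section{Congruences between two points}\label{sec:gcd}

\begin{definition}
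For distinct $x,y\in Y_H(\overline F)$, put
\[ \lambda_v(x,y)=\log\frac{r_v}{d_v(\pi x,\pi y)} \]
if $d_v(\pi x,\pi y)<r_v$ and $x,y$ lie on the same sheet above the disc of radius $r_v$ about $\pi x$. Otherwise put $\lambda_v(x,y)=0$.
\end{definition}

Liouville's inequality on $Y$ gives $\sum_v\lambda_v(x,y)\ll h(x)+h(y)$. This section shows that the implied constant tends to zero as the level grows.

\begin{theorem}\label{thm:gcd}
For every $\eps>0$ there is a constant $C_\eps$ such that, if $q>C_\eps$, then all distinct $x,y\in Y_H(\overline F)$ satisfy
\[ \sum_v\lambda_v(x,y)\le\eps\,(h(x)+h(y))+C_\eps\log q. \]
\end{theorem}

The point of the proof is that, up to coverings of bounded degree, all the curves $Y_H$ are leaves of one algebraic foliation.

\subsection{A foliation independent of the level}

In the Borel case put $S'=S\times_YY_H$. In the non-split case let $S'$ be the double covering of $S\times_YY_H$ which parametrises $\F_q$-embeddings $\F_{q^2}\to\cR$. In both cases $S'\to Y_H$ has bounded degree, and $S'$ is a quotient of $S\times_YY(\fp)$.

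We define an $\OO_K$-stable maximal isotropic subgroup $N\subset\cA^2[p]$ over $S'$. Choose $\beta\in\OO_K/p$ with $\beta\overline\beta=-1$. At the primes of $F$ above $p$ other than $\fp$, let $N$ be the graph of $\beta$. At $\fp$ there are two cases.
\begin{itemize}
\item In the Borel case let $N$ be $(\ell\otimes\OO_K/\fp)^2$, where $\ell\subset\F_q^2$ is the distinguished line.
\item In the non-split case fix $\alpha\in\F_{q^2}\setminus\F_q$ of norm one. It acts on $\cA[\fp]$ through $\SL_2(\F_q)$, so it preserves the Weil pairing. Let $N$ be the graph of $\beta\alpha$.
\end{itemize}
In either case
\begin{equation}\label{eqn:index}
\text{the stabiliser of $N$ in $\Gamma$ has index greater than $q$.}
\end{equation}

The quotient $\cA^2/N$ inherits an $\OO_K$-action, a level $n_0$ structure, and a polarisation which pulls back to $p$ times that of $\cA^2$. The degree of this polarisation does not depend on $\fp$. We obtain a morphism from $S'$ to a fixed smooth fine moduli scheme $M$ over $\overline\Q$, whose universal abelian scheme we call $\cA'$. The signature is $(2,2)$ at $\tau$ and $(4,0)$ at the other real places. As $F\neq\Q$ there is a place of the second kind. Consequently $M$ is projective, and the fibres of $\cA$ and $\cA'$ have potentially good reduction everywhere.

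Let $P$ be the variety of triples $(s,m,\iota)$, where $s\in S$, $m\in M$, and
\[ \iota:H_1^{\mathrm{dR}}(\cA_s^2)\longrightarrow H_1^{\mathrm{dR}}(\cA'_m) \]
is a $K$-linear symplectic similitude which respects the Hodge filtrations. The morphism $P\to S\times M$ is smooth and affine. Over $\C$ we may describe $s$ locally by $z\in\HH$, and $\iota$ by the induced map
\[ g:\Lambda^2\otimes\C\longrightarrow\Lambda'\otimes\C, \]
where $\Lambda'$ is the integral homology of $\cA'_m$. The pair $(z,g)$ determines the Hodge filtration of $\cA'_m$, and the period domain of $M$ is open in its flag variety. Hence $(z,g)$ are local coordinates on $P$.

The curves on which $g$ is constant form a foliation of $P$ whose leaves are \'etale over $S$. It is algebraic and defined over $\overline\Q$, being given by the condition that $\iota$ be horizontal for the Gauss--Manin connections. The isogeny $\cA^2\to\cA^2/N$ defines a morphism
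\[ S'\longrightarrow P,\qquad x\longmapsto\widetilde x, \]
which sends each component of $S'$ into a leaf.

Cover $S\times M$ by finitely many products of affine open sets, and let $P_j$ be their inverse images in $P$. We choose them so small that the de Rham bundles are trivial on each, and that the factor in $S$ has an \'etale coordinate $u_j$. Let $\partial_j$ be the vector field on $P_j$ along the foliation with $\partial_ju_j=1$. Fix a closed embedding of each $P_j$ in an affine space.

\begin{lemma}\label{lem:taylor}
There is a negligible family $(c_v)$ with the following property. For every $x\in S'(\overline\Q)$ and every place $v$ there is an index $j$ such that $\widetilde x\in P_j$ and each affine coordinate $f$ on $P_j$ satisfies
\[ \left|\frac{\partial_j^if(\widetilde x)}{i!}\right|_v\le e^{(i+1)c_v}\qquad(i\geq0). \]
\end{lemma}

\begin{proof}
Since $S\times M$ is projective, we can choose $j$ so that the image of $\widetilde x$ in $S\times M$ has $v$-adically bounded coordinates, with bound $1$ for almost all $v$. Give de Rham homology the Hodge norm at archimedean places, and the norm defined by the good reduction lattice at finite places. These norms come from continuous metrics and from integral models. On our bounded sets they therefore agree with the norms given by the trivialisations, up to constant factors which equal $1$ for almost all $v$.

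At finite places $\iota$ and $p\iota^{-1}$ are induced by isogenies, so they have norm at most $1$. At archimedean places $\iota$ multiplies norms by $\sqrt p$. This proves the case $i=0$.

The series $\sum_i\partial_j^if(\widetilde x)t^i/i!$ solve a fixed system of polynomial differential equations. Cauchy's estimates give the required bound for all $i$ at any fixed finite set of places, and above $p$; at a place above a prime $l$ one uses $|i!|_v\geq|l|_v^i$. At all remaining places $N$ is finite \'etale, so $S'\to P$ extends to the integral models, and $t=u_j-u_j(x)$ is a coordinate on the residue disc of $x$. There the series have integral coefficients.
\end{proof}

\subsection{The Zariski closure of a sequence of pairs}

Suppose given primes $\fp_i$ of norm $q_i\to\infty$, and points $x_i,y_i$ on the corresponding curves $S'$. We assume that $x_i$ and $y_i$ have distinct images in $S$, and that $h(x_i)+h(y_i)\to\infty$. After passing to a subsequence, there is an irreducible closed subvariety $Z\subseteq P\times P$ which contains all the points $(\widetilde x_i,\widetilde y_i)$, while every proper closed subset of $Z$ contains only finitely many of them. The two projections $s,s':Z\to S$ are distinct, and they are not both constant.

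\begin{proposition}\label{prop:monodromy}
Let $\Omega\subseteq P_j(\C)\times\C$ be the open set of $(a,t)$ such that the flow $\exp(t\partial_j)a$ is defined along the segment from $0$ to $t$. Then
\[ \{(a,t)\in\Omega:(a,\exp(t\partial_j)a)\in Z\} \]
has dimension less than $\dim Z$ at each of its points.
\end{proposition}

\begin{proof}
The map $(a,t)\mapsto(a,\exp(t\partial_j)a)$ is injective, because $t$ is the difference of the two values of $u_j$. If the statement fails, then a non-empty analytic open subset of the smooth locus $Z^\circ$ consists of pairs joined by a continuously varying path in a leaf.

On the universal covering of $Z^\circ$ the two projections to $P$ give holomorphic maps $(z,g)$ and $(z',g')$. For a suitable choice of lifts we have $g=g'$ on an open set, and hence everywhere. An element $\sigma\in\pi_1(Z^\circ)$ changes $g$ into $\eta_\sigma g\gamma_\sigma^{-1}$ and $g'$ into $\eta'_\sigma g'\gamma_\sigma'^{-1}$. Here $\gamma,\gamma':\pi_1(Z^\circ)\to\Gamma$ are induced by $s$ and $s'$, and $\eta_\sigma,\eta'_\sigma$ are automorphisms of $\Lambda'$. It follows that
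\begin{equation}\label{eqn:constant}
g\,(\gamma_\sigma^{-1}\gamma'_\sigma)\,g^{-1}=\eta_\sigma^{-1}\eta'_\sigma
\end{equation}
is a constant function for each $\sigma$.

Let $\Gamma_1\subseteq\Gamma$ be generated by the elements $e_\sigma=\gamma_\sigma^{-1}\gamma'_\sigma$. Since $\gamma_\rho^{-1}e_\sigma\gamma_\rho=e_{\sigma\rho}e_\rho^{-1}$, this group is normalised by the image of $\gamma$, and then also by that of $\gamma'$. At least one of these images has finite index in $\Gamma$, as $s$ or $s'$ is non-constant.

Suppose that $\Gamma_1=1$. Then $s$ and $s'$ are non-constant maps to the same component of $S$ which agree on first homology. Their composites with the embedding in the Jacobian differ by a translation which preserves the curve. The genus is at least two, so this translation is trivial and $s=s'$, which is false.

So $\Gamma_1\neq1$. Being torsion-free, it is not central in $B^1$. Its $F$-span is a non-central subalgebra of $B$ normalised by a Zariski dense subgroup of $B^1$, and therefore equals $B$.

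For large $i$, let $g_i$ be the value of $g$ at a lift of $(\widetilde x_i,\widetilde y_i)$. It is induced by an isogeny, and $g_i^{-1}\Lambda'$ is the lattice between $\Lambda^2$ and $p^{-1}\Lambda^2$ corresponding to $N$. By \eqref{eqn:constant}, the $F$-linear automorphism $g_l^{-1}g_i$ of $B^2$ commutes with $\Gamma_1$, hence with $\Gamma$. It carries $g_i^{-1}\Lambda'$ to $g_l^{-1}\Lambda'$. So all these lattices have the same stabiliser in $\Gamma$, contradicting \eqref{eqn:index}.
\end{proof}

\subsection{The auxiliary section}

Let $L$ be the pull-back to $P\times P$ of an ample line bundle on $(S\times M)^2$, chosen to be an exterior square. It is ample, because $P\to S\times M$ is affine. Replacing it by a power, we may assume that finitely many global sections $\sigma_0,\dots,\sigma_r$ define an immersion of $P\times P$. These choices do not depend on $Z$, and we may suppose the charts were chosen so that $L$ is trivialised on each $P_j\times P_{j'}$ by pull-back from $(S\times M)^2$.

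Taylor expansion of $f(a,\exp(t\partial_j)a)$ defines a ring homomorphism
\[ E_j:\OO(P_j\times P_j)\longrightarrow\OO(P_j)[[t]]. \]
Let $I_j$ be the ideal of $Z$ in $P_j\times P_j$.

\begin{proposition}\label{prop:auxiliary}
For every $A>0$ there are integers $k\geq0$ and $m>Ak$, and a section $\Phi$ of $L^{\otimes k}$ over $\overline\Q$ which does not vanish identically on $Z$, such that for all $j$
\[ E_j(\Phi)\in\big(E_j(I_j),\,t^m\big). \]
\end{proposition}

\begin{proof}
The conditions on $\Phi$ are linear and defined over $\overline\Q$, so we may work over $\C$. Put $e=\dim Z$.

We first homogenise, one chart at a time. Let $X=(X_1,X_2,\dots)$ be the affine coordinates on $P_j$. Extend $\partial_j$ to a polynomial vector field of degree at most $b+1$, and write the $\sigma_i$ as polynomials of degree at most $b$, where $b\geq1$ is the same for all charts. Using a new variable $X_0$, make the vector field homogeneous of degree $b+1$ and the $\sigma_i$ homogeneous of degree $b$. The flow $X'=X'(X_0,X,t)$ of the homogenised field has coordinates in the local ring $\mathcal C=\C\{X_0,X,t\}$ of convergent power series. It is homogeneous of weight one if $X_0$ and $X$ have weight $1$ and $t$ has weight $-b$.

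For a homogeneous polynomial $f(X_0,X,X')$, let $f^*\in\mathcal C$ be the result of substituting this flow for $X'$. Let $\cI\subseteq\mathcal C$ be generated by the $f^*$, where $f$ runs through the homogenisations of polynomials vanishing on $Z\cap(P_j\times P_j)$. Let $\cI'=\cI:X_0^\infty$.

Where $X_0\neq0$, the substitution $(X/X_0,X_0^bt)$ identifies the zero set of $\cI$ locally with the product of $\C^\times$ and the set in Proposition~\ref{prop:monodromy}. The zero set of $\cI'$ is the closure of this part, so $\dim\mathcal C/\cI'\le e$. If $\fM$ is the maximal ideal of $\mathcal C$, the Hilbert--Samuel theorem gives
\[ \dim_\C\mathcal C/(\cI'+\fM^l)=O(l^e)\qquad(l\to\infty). \]

For each $k$ choose a space $W_k$ of forms of degree $k$ in the $\sigma_i$ which has dimension $\binom{k+e}{e}$ and restricts injectively to $Z$. Fix an integer $A_1>b+(b+1)A$. The space $\bigoplus_{k\le k_1}W_k$ has dimension $\gg k_1^{e+1}$. So for large $k_1$ it has a non-zero element $\Phi$ such that
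\[ \Phi^*\in\cI'+\fM^{A_1k_1}\qquad\text{in every chart}. \]
These ideals are homogeneous for the weights, and $W_k$ maps to weight $bk$. We may therefore take $\Phi\in W_k$ for a single $k\le k_1$.

A monomial of weight $bk$ in which $t$ has exponent $i$ has total degree $bk+(b+1)i$. If it lies in $\fM^{A_1k_1}$, then
\[ i\geq m:=\left\lceil\frac{(A_1-b)k_1}{b+1}\right\rceil>Ak. \]
Hence $X_0^c\,\Phi^*\equiv\sum_la_lf_l^*\pmod{t^m}$ for some $c$, with $f_l^*$ among the generators of $\cI$. We may take the $a_l$ homogeneous, and then they are polynomials modulo $t^m$. Setting $X_0=1$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gcd}]
Suppose that the theorem fails for some $\eps$. Then there are primes of norm $q_i\to\infty$ and pairs of points with
\[ \sum_v\lambda_v(x_i,y_i)>\eps(h(x_i)+h(y_i))+i\log q_i. \]
The points $\pi x_i$ and $\pi y_i$ are distinct, and $h(x_i)+h(y_i)\to\infty$ by Liouville's inequality.

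Lift $x_i$ to $S'$. The fixed covering $S\to Y$ is trivial over discs whose radius depends only on $v$ and equals $1$ for almost all $v$. Together with Lemma~\ref{lem:split_discs}, this shows that whenever $\lambda_v>c_v$, some lift of $y_i$ lies on the same sheet as the lift of $x_i$. The number of lifts is bounded. So there is one lift, for which we keep the name $y_i$, such that the set $\cV_i$ of places where this happens satisfies
\begin{equation}\label{eqn:failure}
\sum_{v\in\cV_i}\lambda_v\geq\eps'(h(x_i)+h(y_i))+\eps' i\log q_i
\end{equation}
for large $i$. Here $\eps'>0$ is fixed, and $\lambda_v$ still refers to the points of $Y_H$.

Form $Z$ from these lifts, and take $\Phi$ as in Proposition~\ref{prop:auxiliary}, with $A$ to be chosen. For large $i$ we have $\Phi(\widetilde x_i,\widetilde y_i)\neq0$. We drop the index $i$, give $L$ an adelic metric pulled back from $(S\times M)^2$, and allow negligible families to depend on $\Phi$.

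On each product of charts $\Phi$ is a fixed polynomial. The case $i=0$ of Lemma~\ref{lem:taylor} therefore gives $\log\|\Phi(\widetilde x,\widetilde y)\|_v\le c_v$ at every place. We claim that
\begin{equation}\label{eqn:small}
\log\|\Phi(\widetilde x,\widetilde y)\|_v\le-m\lambda_v+c_v\qquad(v\in\cV).
\end{equation}
By the previous bound we may assume that $\lambda_v$ exceeds any given negligible family. Choose $j$ as in Lemma~\ref{lem:taylor} and put $t=u_j(y)-u_j(x)$, so that $\log|t|_v\le-\lambda_v+c_v$. Since $x$ and $y$ lie on the same sheet and $S'$ maps into a leaf, we have $\widetilde y=\exp(t\partial_j)\widetilde x$, the series being convergent. Proposition~\ref{prop:auxiliary} gives a fixed identity
\[ E_j(\Phi)=\sum_la_lE_j(f_l)+t^m\Psi,\qquad a_l\in\OO(P_j)[t],\quad f_l\in I_j. \]
Evaluate it at $(\widetilde x,t)$. The sum vanishes because $(\widetilde x,\widetilde y)\in Z$, and $\log|\Psi|_v\le c_v$ by Lemma~\ref{lem:taylor}. This proves \eqref{eqn:small}.

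The product formula now gives
\[ m\sum_{v\in\cV}\lambda_v\le k\,h_L(\widetilde x,\widetilde y)+O_\Phi(\log q). \]
The Hodge bundle is ample on $M$, and the isogeny $\cA^2\to\cA^2/N$ changes the Faltings height by $O(\log q)$. So $h_L(\widetilde x,\widetilde y)\le C_1(h(x)+h(y)+\log q)$, with $C_1$ independent of $\Phi$. Taking $A=C_1/\eps'$ contradicts \eqref{eqn:failure} for large $i$.
\end{proof}

\section{Estimating the N\'eron--Tate pairing}\label{sec:pairing}

The aim of this section is the following statement. The factor $1/\nu$ in (2) will be essential.

\begin{proposition}\label{prop:pairing}
There are a constant $h_0$ and a Galois-invariant function $b(x,y)$, defined for non-CM points $x,y\in X_H(\overline F)$ of height greater than $h_0$, with the following properties.
\begin{enumerate}
\item If $D$ is the sum of a Galois orbit over $F$, then $\langle[D],[y]\rangle=\sum_{x\in D}b(x,y)$.
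\item If $x\neq y$, then $b(x,y)\le C(h(x)+h(y)+\log q)/\nu$.
\item If $x\ne y$, $\eps>0$ and $q>C_\eps$, then $b(x,y)\geq-\eps(h(x)+h(y))-C_\eps\log q$.
\item $b(x,x)\geq h(x)-C\log q$.
\end{enumerate}
\end{proposition}

\subsection{Green functions}

We work on one geometric component of $Y_H$. At each place we write down a Green function $g_v=g_v^0+\gamma_v$.

If $v$ is archimedean, let $k_t$ be the hyperbolic heat kernel and $\mathrm{vol}\asymp\nu$ the area. Put
\[ g_v=2\pi\int_0^\infty\Big(k_t-\frac1{\mathrm{vol}}\Big)dt,\qquad g_v^0=2\pi\int_0^1k_t\,dt. \]

If $v$ is finite, the components of the special fibre of $Y$ define a finite subset of the Berkovich curve over $\C_v$. Let $\Sigma$ be its inverse image in our component of $Y_H$. Let $g^0_v(\cdot,y)$ be the function which vanishes on $\Sigma$, has a logarithmic pole at $y$, and is harmonic elsewhere. For $a\in\Sigma$ let $\omega_a$ be harmonic off $\Sigma$, equal to $1$ at $a$, and zero on the rest of $\Sigma$. Thus $\omega_a\geq0$ and $\sum_a\omega_a=1$. Let $(G_{ab})$ be the Green matrix, with zero row sums, of the Laplacian induced on $\Sigma$, and put
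\[ \gamma_v(x,y)=\sum_{a,b\in\Sigma}G_{ab}\,\omega_a(x)\omega_b(y). \]
When the model of $Y_H$ is regular and semistable at $v$, the induced Laplacian is that of the dual graph, with edges of length $-\log|\varpi|_v$ for a uniformiser $\varpi$ of $F$. In particular $\gamma_v=0$ at places of good reduction.

In each case $g_v$ is the Green function of a probability measure. Hence
\begin{equation}\label{eqn:neron}
\langle D_1,D_2\rangle=-\sum_vg_v(D_1,D_2)
\end{equation}
for disjoint divisors of degree zero \cite{Zha93}. Call $v$ \emph{special} if we are in the non-split case and $v\mid\fp$. We shall not estimate $\gamma_v$ at special places; it will cancel.

\begin{lemma}\label{lem:green}
There is a negligible family $(c_v)$ such that, for $x\neq y$, the following hold.
\begin{enumerate}
\item $0\le g^0_v(x,y)\le\lambda_v(x,y)+c_v$.
\item Summing over the places which are not special,
\[ -\frac{C\log q}{\nu}\le\sum_v\gamma_v(x,y)\le C\log q. \]
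\item If $v$ is special, then $\gamma_v(D,y)=0$ whenever $D$ is a fibre of $\pi$, or the restriction to our component of a divisor defined over $F$.
\item If $g_v^Y$ is the corresponding Green function on $Y$, and $z\neq\pi x$ lies on the component of $\pi x$, then $|g_v(x,\pi^*z)-g^Y_v(\pi x,z)|\le c_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
By construction $g_v^0\geq0$ and
\begin{equation}\label{eqn:fibre_sum}
g^0_v(x,\pi^*z)=g_v^{0,Y}(\pi x,z)\le-\log d_v(\pi x,z)+c_v.
\end{equation}

(1) This follows from \eqref{eqn:fibre_sum} unless $d_v(\pi x,\pi y)<r_v$ and $x,y$ lie on different sheets. In that case, if $v$ is finite, $g_v^0(x,\cdot)$ is constant on the sheet of $y$, which is an open disc meeting neither $x$ nor $\Sigma$. Moving $y$ towards the boundary of that disc and applying \eqref{eqn:fibre_sum} bounds the constant by $-\log r_v+c_v$. If $v$ is archimedean, write $k_t$ as a sum over the deck group. All terms correspond to distances bounded below, and they form part of the corresponding sum for $Y$, so $g^0_v=O(1)$.

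(2) At $v\mid\fn$, and at $v\mid\fp$ in the Borel case, the dual graph has two vertices joined by $\gg\nu$ edges. So $|\gamma_v|\le c_v/\nu$.

At an archimedean place $k_1$ is bounded by the heat kernel of $Y$. The spectral gap then gives $|k_t-1/\mathrm{vol}|\ll e^{-3t/16}$ for $t\geq1$, and hence $\gamma_v\le C$. Using instead $k_t\geq0$ for $t\le6\log\nu$ gives $\gamma_v\geq-C\log\nu/\nu$.

At $v\mid\fD$ the dual graph has $|\Sigma|\asymp\nu$ vertices and $G_{ab}=\int_0^\infty\big((e^{-t\Delta})_{ab}-1/|\Sigma|\big)dt$. The same argument applies, with the spectral gap for the graph.

(3) The group $H$ acts transitively on $\mathbb P^1(\F_q)$. By Theorem~\ref{thm:models}(4), the special fibre of our component over $F_\fp^{\mathrm{nr}}$ is irreducible. In other words, the inertia group at $v$ permutes $\Sigma$ transitively. So if $D$ is stable under inertia, then $\omega_a(D)$ is independent of $a$. If $D$ is a fibre of $\pi$, then $\omega_a(D)$ is the local degree of $\pi$ at $a$, which is again independent of $a$. Now use that the rows of $(G_{ab})$ sum to zero.

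(4) By \eqref{eqn:fibre_sum} it is enough to bound $\gamma_v(x,\pi^*z)$. At archimedean places and at $v\mid\fD$ we have an unramified covering of surfaces or of graphs. Heat kernels add up over its fibres, so $\gamma_v(x,\pi^*z)=\gamma_v^Y(\pi x,z)=O(1)$. The other places are covered by (3) and by the bound $|\gamma_v|\le c_v/\nu$.
\end{proof}

\subsection{From local to global}

\begin{proof}[Proof of Proposition~\ref{prop:pairing}]
For $x,y$ on the same component of $Y_H$, possibly equal, put
\[ b'(x,y)=\langle[x],[y]\rangle+\sum_{v\text{ special}}\gamma_v(x,y). \]
On different components put $b'(x,y)=0$. By Lemma~\ref{lem:green}(3), $b'$ agrees with the N\'eron--Tate pairing when one argument is summed over a Galois-stable set or over a fibre of $\pi$.

Represent the class $\xi$ of $Y$ by two fixed $\Q$-divisors with disjoint supports, and let $h_0$ exceed the heights of the points in these supports. Their pull-backs, divided by $\nu$, represent the class $\xi$ of $Y_H$. For $x\ne y$ on the same component, \eqref{eqn:neron} and Lemma~\ref{lem:green}(4) give
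\[ b'(x,y)=-\sum_vg^0_v(x,y)-\sum_{v\text{ not special}}\gamma_v(x,y)+\frac{h(x)+h(y)+O(\log q)}{\nu}. \]
Parts (1) and (2) of the same lemma then yield
\begin{equation}\label{eqn:two_sided}
-\sum_v\lambda_v(x,y)-C\log q\ \le\ b'(x,y)\ \le\ \frac{h(x)+h(y)+C\log q}{\nu}.
\end{equation}
This holds trivially for points on different components. By Theorem~\ref{thm:gcd}, $b'$ has properties (2) and (3).

For the diagonal we use the projection formula:
\[ \sum_{y\in\pi^{-1}(\pi x)}b'(x,y)=\langle[\pi x],[\pi x]\rangle=2g_Y\,h(x)+O(1). \]
By \eqref{eqn:two_sided}, the $\nu-1$ terms with $y\neq x$ contribute at most $2h(x)+C\log q$. As $g_Y\geq2$, we get $b'(x,x)\geq2h(x)-C\log q$.

Finally let $e$ be the degree of $Y\to X$. A non-CM point of $X_H$ has $e$ distinct preimages in $Y_H$. Put $b(x,y)=e^{-1}\sum b'(x',y')$, summed over the preimages $x'$ of $x$ and $y'$ of $y$. Properties (1), (2) and (3) follow from those of $b'$. For (4), use the diagonal bound together with (3) for $b'$, taking $\eps=1/(2e)$.
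\end{proof}

\section{From $L$-values to Galois conjugacy}\label{sec:L}

\subsection{The new part of the Jacobian}

The operators $T_\fm$ and $w$ are self-adjoint on $J(F)\otimes\R$, and $w$ commutes with every $T_\fm$. By the Weil bounds,
\begin{equation}\label{eqn:weil}
\|T_\fm\|\le\sigma_0(\fm)\Nm\fm^{1/2},
\end{equation}
where $\sigma_0$ counts divisors. The space is the orthogonal sum of an old and a new part. The old part is the image of $\pi^*$ in the non-split case, and the sum of the images of $\pi^*$ and $w_\fp\pi^*$ in the Borel case.

\begin{lemma}\label{lem:sign}
The eigensystems on the new part of $J$ are those of Hilbert newforms $f$ of parallel weight two and trivial character. The level is $\fD\fp$ in the Borel case and $\fD\fp^2$ in the non-split case. On the $f$-part, $w$ acts as minus the root number of $f$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the local component at $\fp$ of an automorphic representation contributing to $J$. In the Borel case a new $\Pi$ has conductor $\fp$, and its local root number is the eigenvalue of $w_\fp$.

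In the non-split case we use Chen's relation between permutation characters \cite{Che98,dSE00}:
\[ \dim\Pi^{H}=\dim\Pi^{N_s}+\dim\Pi^{\PGL_2(\F_q)}-\dim\Pi^{\mathrm{Borel}}. \]
Here $N_s$ is the normaliser of a split Cartan subgroup, and each group stands for its inverse image in $\PGL_2(\OO_{F,\fp})$. The space $\Pi^{N_s}$ is isomorphic to the $+1$-eigenspace of the Atkin--Lehner involution in level $\Gamma_0(\fp^2)$. So the right-hand side is $2+1-2$ for unramified $\Pi$, which accounts for the old part. It is $1+0-1$ for conductor $\fp$. In all other cases it is zero, except that it is one when $\Pi$ has conductor $\fp^2$ and local root number $+1$.

At $v\mid\fD$ the eigenvalue of $w_v$ is the Fourier coefficient $a(v)=\pm1$, and the local root number is $-a(v)$. Each real place contributes $-1$. The number of primes dividing $\fD$ is congruent to $n-1$ modulo $2$. Multiplying the local signs gives the result.
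\end{proof}

\begin{theorem}[Zhang, Theorem A in \cite{Zha01}]\label{thm:zhang}
Let $f$ be a Hilbert newform over $F$ of parallel weight two and trivial character. Suppose that $[F:\Q]$ is odd or that some prime divides the level exactly once. If $L(f,1)\neq0$, then the abelian variety attached to $f$ has Mordell--Weil rank zero over $F$.
\end{theorem}

The hypothesis on the level holds for our forms, since $n$ is odd when $\fD=(1)$. Thus every $f$ which occurs in the new part of $J(F)\otimes\R$ has $L(f,1)=0$.

Write $L(f,s)=\sum a(\fm)\Nm\fm^{-s}$. The completed $L$-function is $Q^{s/2}\Gamma(s)^nL(f,s)$, where $Q\asymp\nu$ is the same for all the forms in Lemma~\ref{lem:sign}. Put
\[ V(y)=\frac1{2\pi i}\int_{\mathrm{Re}\,s=1}\Gamma(1+s)^ny^{-s}\,\frac{ds}s. \]
This is the probability that a product of $n$ independent standard exponential variables exceeds $y$. So $0\le V\le1$, $V(y)\to1$ as $y\to0$, and $V$ decays rapidly at infinity. If $\eps_f$ is the root number, a contour shift gives, for every $R\geq1$,
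\begin{equation}\label{eqn:afe}
L(f,1)=\sum_\fm\frac{a(\fm)}{\Nm\fm}\left(V\Big(\frac{\Nm\fm}R\Big)+\eps_fV\Big(\frac{R\Nm\fm}Q\Big)\right).
\end{equation}
Accordingly we define operators on $J(F)\otimes\R$ by
\[ \cL_1=\sum_{\fp\nmid\fm}V\Big(\frac{\Nm\fm}R\Big)\frac{T_\fm}{\Nm\fm},\qquad \cL_2=\sum_{\fp\nmid\fm}V\Big(\frac{R\Nm\fm}Q\Big)\frac{T_\fm w}{\Nm\fm}, \]
and put $\cL=\cL_1-\cL_2$.

\begin{lemma}\label{lem:L_norm}
Fix $R$. For large $q$, the operator $\cL$ has norm $O(1/q)$ on the new part of $J(F)\otimes\R$, and norm $O(\nu^{1/2}\log\nu)$ on the old part.
\end{lemma}

\begin{proof}
The second bound follows from \eqref{eqn:weil}. On the new part, by Lemma~\ref{lem:sign} and Theorem~\ref{thm:zhang}, each eigenvalue of $\cL$ is minus the sum of the terms of \eqref{eqn:afe} with $\fp\mid\fm$. In the non-split case these terms vanish. In the Borel case $|a(\fp)|=1$ and $Q\asymp q$, so their sum is $O(1/q)$.
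\end{proof}

\subsection{A positive definite kernel}

For non-CM points $x,y$ of $X_H$, put $\kappa(x,y)=1/\Nm\fd(x,y)$ if they lie in the same prime-to-$\fp$ Hecke orbit, and $\kappa(x,y)=0$ otherwise. Extend $\kappa$ bilinearly. It is symmetric and invariant under $w$.

\begin{lemma}\label{lem:kernel}
There is a constant $c_d>0$ such that $\kappa(E,E)\geq2c_d$ for every non-zero divisor $E=\sum\pm x_i$ supported on at most $2d$ distinct non-CM points.
\end{lemma}

\begin{proof}
We may assume that the points lie in one orbit. Fix a base point in it. To $x$ attach the vector $u_x$, indexed by the edges of all the trees, whose entry is $\sqrt{\log\Nm v}$ on each edge of the path from the base point to $x$ in the tree at $v$, and zero elsewhere. Then $\kappa(x,y)=e^{-|u_x-u_y|^2}$.

The vectors $u_i=u_{x_i}$ may be placed in $\R^{2d}$, and they are at least $\sqrt{\log2}$ apart. Up to a factor depending only on $d$, $\kappa(E,E)$ equals
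\[ \int_{\R^{2d}}\Big(\sum_i\pm e^{-2|u-u_i|^2}\Big)^2du. \]
Suppose this tends to zero along a sequence of configurations. Translate so that $u_1=0$, and pass to a subsequence in which the signs are constant and each $u_i$ converges or tends to infinity. Fatou's lemma gives a non-trivial linear relation among Gaussians with distinct centres, which is impossible.
\end{proof}

\subsection{Comparing the two sums}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
Let $D$ be the sum of the conjugates of $x$, and suppose that $wx$ is not one of them. Then $D$ and $wD$ have disjoint supports. We shall fix a large $R$ and then let $q\to\infty$. We write $o(1)$ for a quantity which tends to zero with $R$ fixed, uniformly in $x$, and $\theta(R)$ for a quantity which tends to zero as $R\to\infty$, uniformly in $q$ and $x$.

By Corollary~\ref{cor:large_height}, $\log q=o(h(x))$. By Lemma~\ref{lem:hecke_height}, applied in both directions, every point of $T_\fm D$ or $T_\fm wD$ with $\Nm\fm\le Q^2$ has height $\asymp h(x)$. In particular Proposition~\ref{prop:pairing} applies to all these points. Put $s=b(x,x)$; this is the same for all conjugates of $x$. Parts (1), (2) and (4) of that proposition give
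\[ s\geq\tfrac12h(x),\qquad \|[D]\|^2\le2ds. \]

\emph{Step 1: the upper bound.} On the fixed curve $X$ we have $\|\pi_*[D]\|^2\ll h(x)$, and in the Borel case also $\|\pi_*w_\fp[D]\|^2\ll h(x)$. Moreover $\pi_*\pi^*=\nu$, and in the Borel case $\pi_*w_\fp\pi^*=T_\fp$ has norm at most $2\sqrt q$. So the old component of $[D]$ has squared norm $\ll h(x)/\nu$. By Lemma~\ref{lem:L_norm},
\begin{equation}\label{eqn:upper}
\langle[D],\cL[D]\rangle=o(1)\,s.
\end{equation}

\emph{Step 2: the short sum.} By \eqref{eqn:weil}, the terms of $\cL_1$ with $\Nm\fm>R^2$ have total norm $\theta(R)$. We expand the others using
\[ \langle[D],T_\fm[D]\rangle=\sum_{x'\in D}\ \sum_{y\in T_\fm D}b(x',y). \]
The number of terms with $y\neq x'$ is bounded in terms of $R$. By Proposition~\ref{prop:pairing}(3) they contribute at least $-o(1)s$. By \eqref{eqn:hecke}, the terms with $y=x'$ contribute
\[ s\sum_{x',x''\in D}\ \sum_{\fm}\frac{V(\Nm\fm/R)}{\Nm\fm}. \]
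Here $x',x''$ run through the pairs lying in a common orbit, and $\fm$ through the ideals $\fd(x',x'')\fa^2$ of norm at most $R^2$ with $\fp\nmid\fa$.

Put $\zeta=\sum_{\fp\nmid\fa}\Nm\fa^{-2}\geq1$. The inner sum differs from $\zeta\,\kappa(x',x'')$ by $\theta(R)$. Indeed both quantities are $O(1/\Nm\fd)$, and for bounded $\Nm\fd$ one applies dominated convergence. Hence
\begin{equation}\label{eqn:short}
\langle[D],\cL_1[D]\rangle\geq\big(\zeta\,\kappa(D,D)-\theta(R)-o(1)\big)s.
\end{equation}

\emph{Step 3: the long sum.} The terms of $\cL_2$ with $\Nm\fm>Q^2$ have total norm $o(1)$. Expand the others in the same way. Since $V\le1$, the terms with $y=x'$ contribute at most $\zeta\,\kappa(D,wD)s$. Since $V\geq0$, Proposition~\ref{prop:pairing}(2) shows that those with $y\neq x'$ contribute at most a constant times
\[ \frac{h(x)}\nu\sum_\fm\frac{\deg T_\fm}{\Nm\fm}V\Big(\frac{R\Nm\fm}Q\Big)\ll\frac{h(x)}\nu\cdot\frac QR\ll\frac sR. \]
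Here we used $\sum_{\Nm\fm\le y}\deg T_\fm/\Nm\fm\ll y$, and the implied constants do not depend on $R$. Hence
\begin{equation}\label{eqn:long}
\langle[D],\cL_2[D]\rangle\le\big(\zeta\,\kappa(D,wD)+\theta(R)+o(1)\big)s.
\end{equation}

\emph{Step 4: conclusion.} By Lemma~\ref{lem:kernel},
\[ \kappa(D,D)-\kappa(D,wD)=\tfrac12\kappa(D-wD,D-wD)\geq c_d. \]
Subtracting \eqref{eqn:long} from \eqref{eqn:short} gives $\langle[D],\cL[D]\rangle\geq(c_d-\theta(R)-o(1))s$. Choose $R$ so that $\theta(R)<c_d/2$. For large $q$ this contradicts \eqref{eqn:upper}.
\end{proof}

\section{The remaining subgroups}\label{sec:subgroups}

By Dickson's classification, a subgroup of $\PGL_2(\F_q)$ which does not contain $\PSL_2(\F_q)$ is of one of the following kinds:
\begin{itemize}
\item it lies in a Borel subgroup or in the normaliser of a Cartan subgroup;
\item it is isomorphic to $A_4$, $S_4$ or $A_5$;
\item it is isomorphic to a subgroup of $\PGL_2(\F_{q'})$ for a proper subfield $\F_{q'}$ of $\F_q$.
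\end{itemize}
The last two kinds are excluded by adapting Serre's study of inertia \cite[\S1]{Ser72}.

\begin{lemma}\label{lem:inertia}
Let $x\in X(\overline F)$ be a non-CM point with $[F(x):F]\le d$. Then the image of $\rho_{x,\fp}$ has order divisible by $q$, or contains an element of order $\gg q$.
\end{lemma}

\begin{proof}
Lift $x$ to $Y$ and apply Theorem~\ref{thm:models}(5), over a field $L$ whose ramification index $e$ over $F_\fp$ is bounded. We may assume that $p>e$. Normalise the valuation of $L$ to have image $\mathbb Z$.

If the connected part of the divisible module has height one, its non-zero $\fp$-torsion points have valuation $e/(q-1)$. Inertia acts on them through a character of order at least $(q-1)/e$, and trivially on the \'etale quotient. So the projective image has an element of order at least $(q-1)/e$.

Otherwise the module is a formal module of height two. The Newton polygon of multiplication by a uniformiser runs from $(1,e)$ to $(q^2,0)$, with at most one further vertex $(q,a)$. If this vertex occurs, then $0<a<e<p$ and some torsion point has valuation $a/(q^2-q)$. So $q$ divides the order of the image, and hence of the projective image. If it does not occur, all non-zero torsion points have valuation $e/(q^2-1)$. Then inertia acts through a cyclic group of order at least $(q^2-1)/e$, whose projective image has order at least $(q+1)/e$.
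\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
The groups $A_4$, $S_4$, $A_5$ and $\PGL_2(\F_{q'})$ have order not divisible by $q$, and their elements have order at most $\max(5,\sqrt q+1)$. By Lemma~\ref{lem:inertia} they do not occur for large $q$.

It remains to exclude the normaliser of a split Cartan subgroup. If the image lay in one, then the curve $X_H$ of Borel type would have two distinct points $y_1,y_2$ above $x$, each of degree at most $2d$. By Theorem~\ref{thm:conj} there are $\sigma_1,\sigma_2\in\Gal(\overline F/F)$ with $\sigma_iy_i=w_\fD w_\fp y_i$.

Pass to the quotient of $X$ by all the $w_v$ with $v\mid\fD$. The $\fp$-power Hecke orbit of the image of $x$ is a tree, in which $y_1$ and $y_2$ define two distinct edges at $x$. The automorphism $\sigma_i$ preserves this tree and reverses the $i$th edge, so its only fixed point is the midpoint of that edge. A product of two tree automorphisms with disjoint non-empty fixed sets is a translation along an axis. Hence the image of $x$ has an infinite orbit under $\sigma_1\sigma_2$, which is absurd for an algebraic point.
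\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\fp$ be an exceptional prime for $x$ of large norm. By Theorem~\ref{thm:split}, $x$ lifts to a point $y$ of one of the two curves $X_H$, with $F(y)=F(x)$. By Theorem~\ref{thm:conj} there is $\sigma\in\Gal(\overline F/F)$ with $\sigma y=wy$. Since $w$ is an involution defined over $F$, the automorphism $\sigma$ preserves $F(y)$ and $\sigma^2$ acts trivially on it. Since $\fD\neq(1)$ and $y$ is not a CM point, we have $wy\neq y$. So $\sigma$ has order two on $F(x)$, and its fixed field is a subfield of index two containing $F$, contrary to the hypothesis.
\end{proof}

\section{Two curves of genus zero}\label{sec:examples}

Both examples are taken from Takeuchi's list of arithmetic triangle groups \cite{Tak77}. In each, $F$ has narrow class number one, so $X$ is geometrically connected.

\begin{example}
Let $F=\Q(\sqrt2)$ and $\fD=(\sqrt2)$. The curve $X$ is uniformised by the triangle group $(3,3,4)$, so it is a conic over $F$. By weak approximation there are infinitely many quartic extensions $k/F$ with Galois group $S_4$ whose local degrees are even above every place where the conic has no points. For each of these $X(k)$ is infinite, and there is no field strictly between $F$ and $k$. By Theorem~\ref{thm:main}, a single constant bounds the exceptional primes of all non-CM points of $X(k)$, for all these fields $k$ at once.
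\end{example}

\begin{example}
Let $F=\Q(\zeta_7)^+$ and $\fD=(1)$. Then $X\cong\mathbb P^1_F$ is uniformised by the Hurwitz triangle group $(2,3,7)$. Let $x$ be a non-CM point of odd degree at most $d$ over $F$. The proof of Theorem~\ref{thm:main} still excludes the Borel case, since $w=w_\fp$ fixes no non-CM point. By Theorem~\ref{thm:split}, for any exceptional prime of sufficiently large norm the image lies in the normaliser of a non-split Cartan subgroup. This is the analogue of Theorem~\ref{thm:classical}, in every odd degree.
\end{example}

\end{document}
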